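\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\act}{\curvearrowright}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bB}{\mathbb B}
\DeclareMathOperator{\Tr}{Tr}
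\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\U}{U}

\begin{document}

\title[Tensor decompositions of Thompson's group factor]{Tensor product decompositions of the von Neumann algebra of R.~Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tensor product decompositions of the von Neumann algebra $L(F)$ of Thompson's group $F$: whenever $L(F)$ is the tensor product of two II$_1$ factors, one of them is hyperfinite. In particular, $L(F)$ is not isomorphic to its tensor square. More generally, the direct powers of $F$ have pairwise non-isomorphic von Neumann algebras and are pairwise not measure equivalent. These statements follow from a solidity theorem, relative to the pointwise stabilisers of cylinders, which holds for every subgroup of Thompson's group $V$. Its proof needs neither exactness, nor weak amenability, nor a spectral gap.
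\end{abstract}

\maketitle

\section*{Introduction}

Thompson's groups $F\subset T\subset V$ act on infinite binary sequences by replacing prefixes, see \cite{CFP96}. The smallest of them resembles a direct product in several ways. It contains its own square, since the elements supported in the left half and those supported in the right half form two commuting copies of $F$. Moreover, Jolissaint proved that its von Neumann algebra is a McDuff factor: $L(F)\cong L(F)\ot R$, where $R$ is the hyperfinite II$_1$ factor \cite{Jol98}. For a long time one could not exclude that $L(F)$ was $R$ itself. This changed with the recent proof that $F$ is nonamenable \cite{OAI26}, see also \cite{KL26}.

Deciding how a II$_1$ factor splits as a tensor product is a basic problem in operator algebras. A II$_1$ factor is \emph{prime} if it is not the tensor product of two II$_1$ factors. Ge proved that the free group factors are prime \cite{Ge98}. Ozawa then showed that the factors of hyperbolic groups are \emph{solid}: diffuse subalgebras have amenable relative commutants \cite{Oza04}. This led to the factorisation theorems of Ozawa and Popa \cite{OP04}, and to other approaches by Popa and by Peterson \cite{Pop08,Pet09}.

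A McDuff factor is never prime. For such a factor the question is whether it splits into two \emph{nonamenable} pieces. We answer this question for $L(F)$.

\medskip\noindent
\underline{\bf Earlier work.}
De Santiago, DeBonis and Khan proved that $L(T)$ and $L(V)$ are prime \cite{dSDK23}. Their argument uses that these factors do not have property Gamma \cite{HO17}, so it does not apply to $F$. Jiang and Wu recently treated the decompositions of $L(F)$ in which one factor is assumed to be hyperfinite: if $P$ is a II$_1$ factor and $P\ot R\cong L(F)$, then $P\cong L(F)$ \cite[Theorem 1.1]{JW26a}. Decompositions into two nonamenable factors remained open. To our knowledge, it was not known whether $L(F)\cong L(F\times F)$, nor whether $F$ and $F\times F$ are measure equivalent.

\medskip\noindent
\underline{\bf Main results.}
We prove that Jolissaint's decomposition is the only one, up to isomorphism of the factors.

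\begin{letterthm}\label{thm:F}
If $L(F)=P\ot Q$ for II$_1$ factors $P$ and $Q$, then one of them is isomorphic to $R$ and the other to $L(F)$. In particular, $L(F)\not\cong L(F)\ot L(F)$.
\end{letterthm}

Our contribution is that one of the two factors is amenable. The identification of the other is then the theorem of Jiang and Wu. Theorem \ref{thm:F} follows from a general bound, proved in Section \ref{sec:decomposition}. We write $F'$ for the commutator subgroup of $F$.

\begin{letterthm}\label{thm:count}
Let $G=G_1\times\dots\times G_n$, where $F'\leq G_i\leq V$ for each $i$. The following assertions hold.
\begin{enumerate}
\item Let $G\act B$ be a trace-preserving action on an amenable tracial von Neumann algebra such that $M=B\rtimes G$ is a factor. If an amplification of $M$ is a tensor product of $m$ nonamenable factors, then $m\leq n$.
\item If $G$ is measure equivalent to a direct product of $m$ nonamenable countable groups, then $m\leq n$.
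\item The factors $L(F^n)$, $n\geq1$, are pairwise not stably isomorphic, and the groups $F^n$ are pairwise not measure equivalent.
\end{enumerate}
\end{letterthm}

\noindent
{\bf Relative solidity.}
The obvious way to produce commuting subgroups of $V$ is to give them disjoint supports. Each of them then fixes a cylinder pointwise. Our key theorem says that this accounts for all nonamenable relative commutants. Below, $G_{[w]}$ is the pointwise stabiliser in $G$ of the cylinder of a finite word $w$, and $\prec$ is Popa's intertwining relation (see Subsection \ref{subsec:intertwining}).

\begin{letterthm}\label{thm:solid}
Let $G$ be any subgroup of $V$, let $G\act B$ be a trace-preserving action on an amenable tracial von Neumann algebra, and put $M=B\rtimes G$. For every von Neumann subalgebra $Q\subset M$, either $Q'\cap M$ is amenable, or $Q\prec B\rtimes G_{[w]}$ for some word $w$.
\end{letterthm}

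This is proved in Section \ref{sec:solid}. It also extends the primeness of $L(T)$ and $L(V)$ to all ergodic actions.

\begin{letterthm}\label{thm:prime}
For every ergodic probability measure preserving action of $G=T$ or $G=V$ on a standard probability space $X$, the factor $L^\infty(X)\rtimes G$ is prime.
\end{letterthm}

\noindent
\underline{\bf The method.}
The usual tools are not available for $F$. Ozawa's method requires exactness, which is unknown for the Thompson groups. The method of Popa and Vaes \cite{PV14} requires weak amenability, which fails \cite{Fuj26}.

We start from Farley's cocycle \cite{Far03}, in the form given by Hughes \cite{Hug09}. It gives a deformation $\alpha_\theta$ of $M$, a discrete variant of the Gaussian deformation of \cite{Sin11}. As in Popa's spectral gap argument \cite{Pop08}, the unitaries $\alpha_\theta(u)u^*$ with $u\in\U(Q)$ almost commute with $Q'\cap M$. Each of them describes a random finite family of charts of the Cantor space. Such a family can have a nonamenable stabiliser, so the standard argument stops here.

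Two further steps are needed. First, if $Q$ does not intertwine into any $B\rtimes G_{[w]}$, then the family can be made dense at any prescribed scale. Second, we multiply \emph{infinitely many} of these unitaries, taken in independent copies of the deformation and at finer and finer scales. The product defines an almost central state. In its GNS representation the group acts amenably, so the resulting von Neumann algebra is injective. This infinite product takes the place of exactness. Finite products of almost central vectors are used in \cite{PV14}, and the inductive choice of scales is in the spirit of \cite{KV83}.

\medskip\noindent
{\bf What remains open.}
Our arguments do not decide whether $F$ is quasi-isometric to $F\times F$, nor whether $F$ is exact.

\medskip\noindent
\underline{\bf Plan of the article.}
Section \ref{sec:prelim} fixes notation and recalls standard facts. Section \ref{sec:charts} contains two combinatorial lemmas on $V$. Section \ref{sec:solid} is the core of the paper and proves Theorem \ref{thm:solid}. Section \ref{sec:decomposition} deduces the other three theorems.

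\section{Preliminaries}\label{sec:prelim}

\noindent
{\bf Conventions.}
A tracial von Neumann algebra has separable predual and comes with a faithful normal tracial state $\tau$. Subalgebras are unital von Neumann subalgebras. The words \emph{amenable} and \emph{injective} are synonyms, and ucp stands for unital completely positive. Conditional expectations need not be normal.

\subsection{The Thompson groups}
Let $\fC=\{0,1\}^{\N}$, with the lexicographic order. For a finite binary word $w$, possibly empty, define $s_w:\fC\to\fC$ by $s_w(x)=wx$. Its image $[w]$ is a \emph{cylinder} of length $|w|$. Put $\cS=\{s_w: w\text{ a word}\}$.

The group $V$ consists of the homeomorphisms $g$ of $\fC$ such that $gs_w\in\cS$ for all sufficiently long $w$. We write $r(g)$ for the least $r\geq0$ such that this holds whenever $|w|\geq r$. The subgroups $F$ and $T$ consist of the elements preserving the order and the cyclic order, respectively. For $G\leq V$ and $I\subset\fC$, let $G_I$ be the pointwise stabiliser of $I$ in $G$.

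An \emph{interior interval} is a nonempty clopen order interval of $\fC$ containing neither $0^\infty$ nor $1^\infty$. For example, $[w01]$ is an interior interval for every $w$. Interior intervals correspond to the real intervals $[a,b]$ with $0<a<b<1$ dyadic. Any two of them lie in a third, and $F'$ permutes them transitively, see \cite[Section 4]{CFP96}.

\subsection{Amenability}
We use the following facts, see \cite{Con76} and \cite[Chapter XV]{Tak03}.
\begin{itemize}
\item A von Neumann algebra $\cN\subset\bB(\cH)$ is injective if and only if $\cN'$ is.
\item A von Neumann subalgebra which is the range of a conditional expectation from an injective algebra is injective.
\item A subalgebra $P$ of a tracial algebra $M$ is amenable if some state on $\bB(L^2M)$ extends $\tau$ and is invariant under conjugation by $\U(P)$.
\item Every amenable II$_1$ factor is isomorphic to $R$.
\end{itemize}

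\subsection{Crossed products and intertwining}\label{subsec:intertwining}
Let $G$ be a countable group acting on a tracial algebra $B$ and preserving the trace. Put $M=B\rtimes G$. Each $x\in M$ has a Fourier expansion $x=\sum_g x(g)u_g$, converging in $L^2M$, with $x(g)\in B$ and $\|x(g)\|\leq\|x\|$. For $E\subset G$, let $e_E$ be the projection of $L^2M$ onto the closed span of the $Bu_g$ with $g\in E$.

For $H\leq G$, the basic construction $\langle M,e_H\rangle$ is the commutant of the right action of $B\rtimes H$. It contains the projections $e_{gH}=u_ge_Hu_g^*$. It carries a faithful normal semifinite trace $\Tr=\Tr_H$ such that $\Tr(xe_Hy)=\tau(xy)$ and
\begin{equation}\label{eq:trace}
\langle Yx,x\rangle=\Tr(Yxe_Hx^*)\qquad\text{for } x,y\in M,\ Y\in\langle M,e_H\rangle.
\end{equation}
Following Popa \cite[Theorem 2.1]{Pop06}, we write $Q\prec B\rtimes H$ if $Q'\cap\langle M,e_H\rangle$ contains a nonzero projection of finite trace. The next lemma is his averaging argument.

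\begin{lemma}\label{lem:average}
Let $A\subset B$ be a subalgebra and let $\cG\leq\U(M)$ be a group normalising $A$. Let $E=H_1t_1\cup\dots\cup H_kt_k$ with $H_i\leq G$ and $t_i\in G$. If $\inf_{u\in\cG}\|e_Eu\|_2>0$, then $(A\cup\cG)''\prec B\rtimes H_i$ for some $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, every $u\in\cG$ satisfies
\[\|e_Eu\|_2^2\leq\sum_i\|e_{t_i^{-1}H_i}u^*\|_2^2=\sum_i\Tr_{H_i}\big(e_{t_i^{-1}H_i}\,u^*e_{H_i}u\big).\]
Hence $0$ is not in the closed convex hull of the vectors $(u^*e_{H_i}u)_i$, $u\in\cG$, inside $\bigoplus_iL^2(\langle M,e_{H_i}\rangle,\Tr_{H_i})$. Let $(a_i)_i$ be the element of minimal norm of this hull. Each $a_i$ is a square-integrable positive contraction. It commutes with $\cG$ by uniqueness, and with $A$ because every $u^*e_{H_i}u$ does. Some $a_i$ is nonzero, and one of its spectral projections is as required.
\end{proof}

\section{Charts and configurations}\label{sec:charts}

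In this section $G$ is an arbitrary subgroup of $V$.

\subsection{Charts}
A \emph{chart} is a map $gs_w:\fC\to\fC$ with $g\in V$ and $w$ a word. Charts are injective and have clopen images. They form a countable set on which $V$ acts by composition. For $g\in V$ put
\[D(g)=\cS\mathbin{\triangle}g\cS.\]
This set is finite: it is contained in $\{gs_w:|w|<r(g)\}\cup\{s_w:|w|<r(g^{-1})\}$. Let $n_w(g)$ be the number of charts in $D(g)$ whose image meets $[w]$.

\begin{definition}
A subset of $G$ is \emph{small} if it is contained in a finite union of cosets $G_{[v]}t$, where $v$ is a word and $t\in G$.
\end{definition}

The following lemma is a local form of the properness of Farley's cocycle.

\begin{lemma}\label{lem:small}
For every word $w$ and every $N\geq0$, the set $\{g\in G:n_w(g)\leq N\}$ is small.
\end{lemma}

\begin{proof}
Suppose that $n_w(g)\leq N$. Among the $N+1$ words $v=w0^k$ with $0\leq k\leq N$, there is one with $s_v\notin D(g)$. Then $s_v=gs_{v'}$ for some word $v'$.

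The prefixes $p$ of $v'$ give $|v'|+1$ distinct charts $gs_p\in g\cS$, whose images all contain $[v]$. Only $|v|+1$ elements of $\cS$ have an image containing $[v]$. The remaining charts $gs_p$ lie in $D(g)$ and their images meet $[w]$. Hence $|v'|\leq|v|+N$, and there are finitely many possibilities for $(v,v')$.

Finally, if $g,t\in G$ satisfy $gs_{v'}=s_v=ts_{v'}$, then $gt^{-1}s_v=s_v$, that is, $g\in G_{[v]}t$.
\end{proof}

\subsection{Dense configurations}
A \emph{configuration} is a finite set of charts. Configurations form a countable abelian group $\Omega$ under symmetric difference, and $G$ acts on it by automorphisms. Write $U(\omega)$ for the union of the images of the charts in $\omega\in\Omega$.

\begin{definition}
A configuration $\omega$ is \emph{$r$-dense} if $U(\omega)$ meets every cylinder of length $r$. The set of $r$-dense configurations is denoted by $\Omega_r$.
\end{definition}

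The sets $\Omega_r$ decrease with $r$. Since each $g^{-1}[w]$ contains a cylinder, for $g\in G$ and $k\geq0$ we have
\begin{equation}\label{eq:dense}
g\Omega_r\subset\Omega_k\quad\text{for all sufficiently large } r.
\end{equation}

A dense configuration may have a large stabiliser. However, for elements that are coarser than its scale, it behaves like a point with finite stabiliser. A related use of eventually equivariant parametrisations of intervals appears in \cite{JW26b}.

\begin{lemma}\label{lem:equivariant}
There is a map $\Omega\to\Prob(G)$, $\omega\mapsto\mu_\omega$, such that
\[\mu_{g\omega}(gh)=\mu_\omega(h)\qquad\text{for all } g,h\in G\text{ and }\omega\in\Omega_{r(g)}.\]
\end{lemma}

\begin{proof}
Call $\omega$ \emph{covering} if $U(\omega)=\fC$. An element of $G$ fixing each chart of a covering configuration is the identity. Thus $G$ acts on covering configurations with finite stabilisers. Hence there is a $G$-equivariant map $\nu$ from covering configurations to $\Prob(G)$.

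For any $\omega$, the clopen set $\fC\setminus U(\omega)$ is the disjoint union of its finitely many maximal cylinders. Let $\widehat\omega$ be obtained from $\omega$ by adding $s_v$ for each such cylinder $[v]$. It is covering, and we set $\mu_\omega=\nu(\widehat\omega)$. It suffices to show that $\widehat{g\omega}=g\widehat\omega$ when $\omega\in\Omega_{r(g)}$.

Let $[v]$ be a maximal cylinder disjoint from $U(\omega)$. By density, $|v|>r(g)$. Write $v=v_0a$, where $a$ is the last letter. Then $gs_{v_0}=s_p$ for some word $p$, and so $gs_v=s_{pa}$. The cylinder $[pa]$ is disjoint from $U(g\omega)=gU(\omega)$, while $[p]=g[v_0]$ meets it. Therefore $[pa]$ is a maximal cylinder disjoint from $U(g\omega)$. As $[v]$ varies, these cylinders cover $\fC\setminus U(g\omega)$, so every maximal cylinder arises in this way. This proves $\widehat{g\omega}=g\widehat\omega$.
\end{proof}

\section{Amenability of relative commutants}\label{sec:solid}

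{\bf In this section $G\leq V$, the tracial algebra $B$ is amenable, and $M=B\rtimes G$.}

\begin{theorem}\label{theo:amenable}
Let $P\subset M$ be a subalgebra. Suppose that
\begin{equation}\label{eq:escape}
\inf\{\|e_Eu\|_2: u\in\U(P'\cap M)\}=0\quad\text{for every small } E\subset G.
\end{equation}
Then $P$ is amenable.
\end{theorem}

Theorem \ref{thm:solid} follows at once. Indeed, if $P=Q'\cap M$ is not amenable, then \eqref{eq:escape} fails for some finite union of cosets $G_{[v]}t$. Lemma \ref{lem:average} then applies with $A=\C$ and $\cG=\U(Q)$.

\subsection{A larger algebra}
Let $\Omega^{(\infty)}=\bigoplus_{k\geq1}\Omega$, with the diagonal action of $G$, and put
\[\widetilde M=\big(B\ot L(\Omega^{(\infty)})\big)\rtimes G.\]
Write $\lambda_\omega$ for the canonical unitary of $\omega=(\omega_k)_k\in\Omega^{(\infty)}$. Let $M^{(k)}\subset\widetilde M$ be generated by $M$ and the $k$-th copy of $\Omega$. We have an orthogonal decomposition
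\[L^2\widetilde M=\bigoplus_{\omega\in\Omega^{(\infty)}}\lambda_\omega L^2M.\]
For $f\in\ell^\infty(\Omega)$, let $m_k(f)$ be the operator that multiplies the summand of index $\omega$ by $f(\omega_k)$. The identity $u_g\lambda_\omega=\lambda_{g\omega}u_g$ gives the following rules.
\begin{enumerate}
\item[(R1)] The operator $m_k(f)$ commutes with left multiplication by $B$ and by the $l$-th copy of $\Omega$, for $l\neq k$.
\item[(R2)] We have $u_g^*m_k(f)u_g=m_k(f(g\,\cdot))$.
\item[(R3)] The operator $m_k(f)$ commutes with right multiplication by $M^{(l)}$ for $l\neq k$, and in particular with right multiplication by $M$.
\end{enumerate}

\subsection{Almost central unitaries with dense configurations}

\begin{lemma}\label{lem:deformation}
Assume \eqref{eq:escape}. Let $X\subset P$ be finite, let $\varepsilon>0$ and let $k,r\geq1$. There is a unitary $\xi\in M^{(k)}$ such that
\[\|x\xi-\xi x\|_2\leq\varepsilon\ \text{ for } x\in X,\qquad\text{and}\qquad\|(1-m_k(1_{\Omega_r}))\xi\|_2\leq\varepsilon.\]
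\end{lemma}

\begin{proof}
We identify $\Omega$ with its $k$-th copy. For $g\in G$, define a self-adjoint element of the abelian algebra $L(\Omega)$ by
\[c(g)=\sum_{s\in g\cS\setminus\cS}\lambda_{\{s\}}-\sum_{s\in\cS\setminus g\cS}\lambda_{\{s\}}.\]
The identity $1_{gh\cS}-1_\cS=(1_{g\cS}-1_\cS)+g(1_{h\cS}-1_\cS)$ gives $c(gh)=c(g)+u_gc(h)u_g^*$. Hence, for real $\theta$, the formula
\[\alpha_\theta(bu_g)=e^{i\theta c(g)}bu_g\qquad(b\in B,\ g\in G)\]
defines a trace-preserving $*$-homomorphism $\alpha_\theta:M\to M^{(k)}$. For $x\in M$, dominated convergence shows that
\[\|\alpha_\theta(x)-x\|_2^2=\sum_g\|e^{i\theta c(g)}-1\|_2^2\,\|x(g)\|_2^2\longrightarrow0\quad\text{as }\theta\to0.\]
Fix $\theta\in(0,\pi/2)$ such that $\|\alpha_\theta(x)-x\|_2\leq\varepsilon/2$ for all $x\in X$.

Let $u\in\U(P'\cap M)$ and put $\xi=\alpha_\theta(u)u^*$. Each $x\in X$ commutes with $u$, so $\alpha_\theta(x)$ commutes with $\alpha_\theta(u)$. Therefore
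\[\|x\xi-\xi x\|_2=\|x\alpha_\theta(u)-\alpha_\theta(u)x\|_2\leq2\|x-\alpha_\theta(x)\|_2\leq\varepsilon.\]

It remains to choose $u$. Put $p=\sin^2\theta$. Each $\lambda_{\{s\}}$ is a self-adjoint unitary, so
\[e^{i\theta c(g)}=\prod_{s\in D(g)}\big(\cos\theta\pm i\sin\theta\,\lambda_{\{s\}}\big)=\sum_{\omega\subset D(g)}\gamma(g,\omega)\lambda_\omega.\]
Here $|\gamma(g,\cdot)|^2$ is the law of the random subset of $D(g)$ that keeps each chart independently with probability $p$. For this law, the probability that $U(\omega)$ misses $[w]$ is $(1-p)^{n_w(g)}$.

The components of $\alpha_\theta(u)$ and of $\xi$ in $\lambda_\omega L^2M$ both have squared norm $\sum_g|\gamma(g,\omega)|^2\|u(g)\|_2^2$. Thus, for every $N$,
\begin{align*}
\|(1-m_k(1_{\Omega_r}))\xi\|_2^2&\leq\sum_{|w|=r}\sum_{g\in G}(1-p)^{n_w(g)}\|u(g)\|_2^2\\
&\leq2^r\big((1-p)^N+\|e_Eu\|_2^2\big),
\end{align*}
where $E=\bigcup_{|w|=r}\{g\in G:n_w(g)\leq N\}$. Choose $N$ with $2^r(1-p)^N\leq\varepsilon^2/2$. The set $E$ is small by Lemma \ref{lem:small}, so \eqref{eq:escape} provides $u$ with $2^r\|e_Eu\|_2^2\leq\varepsilon^2/2$.
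\end{proof}

\subsection{A criterion for injectivity}
Amenable actions generate injective algebras \cite{Zim77,AD87}. We need this principle in a representation that need not be regular, so we include a proof.

\begin{lemma}\label{lem:injective}
Let $\cC\subset\bB(\cH)$ be an injective von Neumann algebra and let $(v_g)_{g\in G}$ be a unitary representation normalising $\cC$. Suppose that the centre of $\cC$ contains projections $q_k$ and positive elements $a_{k,h}$, for $k\geq1$ and $h\in G$, such that:
\begin{enumerate}
\item $\sum_ha_{k,h}=1$ strongly for each $k$;
\item $q_k\to1$ strongly;
\item for each $g\in G$ and all large $k$, we have $q_kv_g^*a_{k,gh}v_g=q_ka_{k,h}$ for every $h$.
\end{enumerate}
Then the von Neumann algebra $\cN$ generated by $\cC$ and the $v_g$ is injective.
\end{lemma}

\begin{proof}
The $a_{k,h}$ and $q_k$ are also central in $\cC'$. Hence
\[\Phi_k(Y)=\sum_ha_{k,h}\,v_hYv_h^*\]
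defines a ucp map $\cC'\to\cC'$, which is the identity on $\cN'$. Fix $Y\in\cC'$ and $g\in G$. We have
\[v_g^*\Phi_k(Y)v_g=\sum_h(v_g^*a_{k,gh}v_g)\,v_hYv_h^*.\]
So the bounded sequence $Y_k=v_g^*\Phi_k(Y)v_g-\Phi_k(Y)$ satisfies $Y_k=Y_k(1-q_k)$ for large $k$, and it tends strongly to $0$. The pointwise weak$^*$ limit of $\Phi_k$ along a free ultrafilter is therefore a conditional expectation from $\cC'$ onto $\cN'$. As $\cC'$ is injective, so are $\cN'$ and $\cN$.
\end{proof}

\subsection{The infinite product}

\begin{proof}[Proof of Theorem \ref{theo:amenable}]
Fix a finite set $X\subset\U(P)$ and $\varepsilon>0$. We construct a state $\psi$ on $\bB(L^2M)$ such that
\begin{equation}\label{eq:goal}
\psi|_M=\tau\quad\text{and}\quad|\psi(x^*Yx)-\psi(Y)|\leq2\varepsilon\|Y\|
\end{equation}
for all $x\in X$ and $Y\in\bB(L^2M)$. A weak$^*$ cluster point of these states, as $X$ grows and $\varepsilon\to0$, then shows that $P$ is amenable.

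Let $g_1,g_2,\dots$ be a sequence exhausting $G$ and put $q_k=m_k(1_{\Omega_k})$.

\medskip\noindent
{\bf Claim 1.} There are unitaries $\xi_k\in M^{(k)}$ whose products $\eta_k=\xi_1\cdots\xi_k$ satisfy
\begin{align}
\|x\eta_k-\eta_kx\|_2&\leq\varepsilon&&\text{for } x\in X,\label{eq:central}\\
\|(1-q_k)u_{g_j}\eta_k\|_2&\leq1/k&&\text{for } j\leq k.\label{eq:scale}
\end{align}

Put $\eta_0=1$ and suppose that $\eta_{k-1}$ has been constructed. For $j\leq k$, the unitary $y=u_{g_j}\eta_{k-1}$ has a Fourier expansion $\sum_ty(t)u_t$. Its coefficients are contractions in the algebra generated by $B$ and the first $k-1$ copies of $\Omega$. They commute with $q_k$ by (R1).

Choose a finite set $S\subset G$ such that $\|y-\sum_{t\in S}y(t)u_t\|_2\leq1/(2k)$ for each of these $k$ unitaries $y$. By \eqref{eq:dense} there is $r$ with $t\Omega_r\subset\Omega_k$ for all $t\in S$. Using (R2), every unitary $\xi\in\widetilde M$ satisfies
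\[\|(1-q_k)y\xi\|_2\leq\frac1{2k}+\sum_{t\in S}\|(1-q_k)u_t\xi\|_2\leq\frac1{2k}+|S|\,\|(1-m_k(1_{\Omega_r}))\xi\|_2.\]
Lemma \ref{lem:deformation} gives $\xi_k\in\U(M^{(k)})$ for which the right side is at most $1/k$, and such that $\|x\xi_k-\xi_kx\|_2\leq2^{-k}\varepsilon$ for $x\in X$. This proves \eqref{eq:scale}. Adding the commutator estimates proves \eqref{eq:central}.

\medskip
Let $\cN_k\subset\bB(L^2\widetilde M)$ be the von Neumann algebra generated by the left action of $M$ and by $m_j(\ell^\infty(\Omega))$ for $j\leq k$. Let $\cD$ be the norm closure of $\bigcup_k\cN_k$. By (R3), right multiplication by $\xi_l$ commutes with $\cN_k$ whenever $l>k$. Hence the formula
\[\varphi(Y)=\langle Y\eta_l,\eta_l\rangle\qquad(Y\in\cN_k,\ l\geq k)\]
does not depend on $l$ and defines a state on $\cD$. Its restriction to $M$ is $\tau$.

Let $(\pi,\cH,\zeta)$ be the GNS representation of $\varphi$ and put $\cN=\pi(\cD)''$. For $l\geq k$ and $Z\in\cN_l$, the functional $Y\mapsto\varphi(Z^*YZ)=\langle YZ\eta_l,Z\eta_l\rangle$ is normal on $\cN_k$. Since the vectors $\pi(Z)\zeta$ are dense, $\pi$ is normal on each $\cN_k$.

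\medskip\noindent
{\bf Claim 2.} The von Neumann algebra $\cN$ is injective.

Let $\cA$ be the abelian von Neumann algebra generated by all the $\pi(m_k(f))$. It commutes with $\pi(B)$, so it is central in $\cC=(\pi(B)\cup\cA)''$. The algebra $\pi(B)'$ is injective. Averaging over the abelian group $\U(\cA)$ with an invariant mean gives a conditional expectation from $\pi(B)'$ onto $\cC'$. Thus $\cC$ is injective.

The unitaries $v_g=\pi(u_g)$ normalise $\cC$. Together with $\cC$ they generate $\cN$, because $\pi$ is normal on each $\cN_k$. We apply Lemma \ref{lem:injective} to the projections $\pi(q_k)$ and the elements
\[a_{k,h}=\pi\big(m_k(\omega\mapsto\mu_\omega(h))\big),\]
where $\mu$ comes from Lemma \ref{lem:equivariant}. Condition (1) holds by normality. Condition (3) holds for $k\geq r(g)$, by (R2) and Lemma \ref{lem:equivariant}.

For condition (2), note that the vectors $cv_g\zeta$, with $c\in\cC$ and $g\in G$, span a dense subspace of $\cH$. As $\pi(q_k)$ commutes with $c$, the estimate \eqref{eq:scale} gives
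\[\|\pi(1-q_k)cv_g\zeta\|\leq\|c\|\,\|\pi(1-q_k)v_g\zeta\|=\|c\|\,\|(1-q_k)u_g\eta_k\|_2\longrightarrow0.\]
This proves the claim.

\medskip
By injectivity, $\pi|_M$ extends to a ucp map $\Psi:\bB(L^2M)\to\cN$. It contains $M$ in its multiplicative domain. Put $\psi=\langle\Psi(\cdot)\zeta,\zeta\rangle$, so that $\psi|_M=\tau$.

Let $x\in X$ and $Y\in\cN_k$. Right multiplication by $x$ commutes with $Y$, so \eqref{eq:central} gives
\[|\varphi(x^*Yx)-\varphi(Y)|=|\langle Y(x\eta_k),x\eta_k\rangle-\langle Y(\eta_kx),\eta_kx\rangle|\leq2\varepsilon\|Y\|.\]
The vector states of $\pi(x)\zeta$ and $\zeta$ are therefore at distance at most $2\varepsilon$ on $\pi(\cD)$. By Kaplansky's density theorem, the same holds on $\cN$. Composing with $\Psi$ gives \eqref{eq:goal}.
\end{proof}

\begin{remark}
The second alternative in Theorem \ref{thm:solid} is needed: for $G=F,T,V$, the subalgebras $L(G_{[0]})$ and $L(G_{[1]})$ commute and are both nonamenable.
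\end{remark}

\section{Classification of tensor product decompositions}\label{sec:decomposition}

\subsection{Regular subalgebras}
A subalgebra $Q\subset M=B\rtimes G$ is \emph{regular} if its normaliser generates $M$. For $H\leq G$, let $Z_H(Q)$ be the supremum of the finite trace projections of $Q'\cap\langle M,e_H\rangle$. These projections form an upward directed set, and $Z_H(Q)\neq0$ if and only if $Q\prec B\rtimes H$. The next two lemmas are variants of standard intertwining arguments, compare \cite[Section 2]{DHI19}.

\begin{lemma}\label{lem:z}
Let $Q\subset M$ be regular. The following assertions hold.
\begin{enumerate}
\item The operator $Z_H(Q)$ is right multiplication by a projection $z_H\in B'\cap M$.
\item We have $z_{gHg^{-1}}=u_gz_Hu_g^*$ for $g\in G$.
\item If $H\leq K\leq G$, then $z_H\leq z_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normaliser of $Q$ preserves $Q'\cap\langle M,e_H\rangle$ and $\Tr$. So $Z_H(Q)$ commutes with $M$, and it is right multiplication by a projection of $M$. This projection commutes with $B$, because $\langle M,e_H\rangle$ commutes with the right action of $B$.

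(2) Let $\rho$ be right multiplication by $u_g^*$. It commutes with $M$, and $\rho e_H\rho^*=u_g^*e_{gHg^{-1}}u_g$. Hence conjugation by $\rho$ is a trace-preserving isomorphism from $\langle M,e_H\rangle$ onto $\langle M,e_{gHg^{-1}}\rangle$ which fixes $Q$. It sends $Z_H(Q)$ to $Z_{gHg^{-1}}(Q)$.

(3) Let $e\in Q'\cap\langle M,e_H\rangle$ be a projection of finite trace. Note that $\langle M,e_K\rangle\subset\langle M,e_H\rangle$. The functional $Y\mapsto\Tr_H(eYe)$ on $\langle M,e_K\rangle$ is positive, normal and invariant under conjugation by $\U(Q)$. Let $d$ be its density with respect to $\Tr_K$. For $\delta>0$, the projection $1_{(\delta,\infty)}(d)$ has finite trace and commutes with $Q$. Thus the functional vanishes on $1-Z_K(Q)$, which means that $e\leq Z_K(Q)$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $P,Q\subset M$ be subalgebras. Suppose that a group $\cG\leq\U(Q)$ normalises $P$, and that $P$ and $\cG$ generate $M$. If $Z_H(P)=Z_H(Q)=1$, then $H$ has finite index in $G$.
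\end{lemma}

\begin{proof}
There are finite trace projections $e\in P'\cap\langle M,e_H\rangle$ and $f\in Q'\cap\langle M,e_H\rangle$ with $\Tr(ef)>0$. Let $a$ be the element of minimal norm in the closed convex hull of $\{ueu^*:u\in\cG\}$ in $L^2(\langle M,e_H\rangle,\Tr)$. It is a positive contraction with $\Tr(a)\leq\Tr(e)$. It commutes with $P$ and $\cG$, hence with $M$. It is nonzero because $\Tr(af)=\Tr(ef)$. The numbers $\Tr(ae_{gH})$, for $gH\in G/H$, are all equal and have sum $\Tr(a)\in(0,\infty)$. So $G/H$ is finite.
\end{proof}

\subsection{Counting commuting subalgebras}
{\bf In this subsection $G=G_1\times\dots\times G_n$ with $F'\leq G_i\leq V$, the algebra $B$ is amenable, and $M=B\rtimes G$ is a factor.}

Partition $\fC$ into cylinders $[c_1],\dots,[c_n]$. We view $G$ as a subgroup of $V$ by letting $G_i$ act on $[c_i]$ through $s_{c_i}$, and trivially elsewhere. For an interior interval $I$, let $H(i,I)$ be the pointwise stabiliser of $s_{c_i}(I)$ in $G$. It has infinite index, since $I$ has an infinite $F'$-orbit.

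\begin{proposition}\label{prop:zero-one}
Let $Q\subset M$ be regular and let $1\leq i\leq n$. The projection $Z_{H(i,I)}(Q)$ does not depend on the interior interval $I$, and it equals $0$ or $1$.
\end{proposition}

\begin{proof}
Write $z_I=z_{H(i,I)}$. By Lemma \ref{lem:z}(2) and the transitivity of $F'$, all the $z_I$ have the same trace. If $I\subset J$, then $z_J\leq z_I$ by Lemma \ref{lem:z}(3), and so $z_J=z_I$. Any two interior intervals lie in a third, hence all the $z_I$ are equal to one projection $z$.

Let $g\in G_i$. Choose words with $gs_w=s_v$. Then $g$ maps the interior interval $[w01]$ onto the interior interval $[v01]$, so $u_g$ commutes with $z$. The same holds for $g\in G_j$ with $j\neq i$, since then $g\in H(i,I)$. As $z$ also commutes with $B$, it is central in the factor $M$.
\end{proof}

We say that $Q$ is \emph{confined at $i$} if this projection equals $1$. Every cylinder contains a set $s_{c_i}(I)$, so every $G_{[w]}$ is contained in some $H(i,I)$. By Lemma \ref{lem:z}(3), a regular subalgebra $Q$ therefore satisfies
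\begin{equation}\label{eq:confined}
Q\prec B\rtimes G_{[w]}\text{ for some } w\quad\Longrightarrow\quad Q\text{ is confined at some } i.
\end{equation}

The next statement treats tensor products and measure equivalence together.

\begin{theorem}\label{theo:count}
Let $A\subset B$ be a subalgebra. Let $\cG_1,\dots,\cG_m$ be pairwise commuting subgroups of $\U(M)$ which normalise $A$ and which, together with $A$, generate $M$. If every $\cG_j''$ is nonamenable, then $m\leq n$.
\end{theorem}

\begin{proof}
Let $\widehat\cG_j$ be the group generated by the $\cG_l$ with $l\neq j$, and put
\[P_j=(A\cup\cG_j)'',\qquad Q_j=(A\cup\widehat\cG_j)''.\]
Both algebras are normalised by $\U(A)$ and by all the $\cG_l$. Hence they are regular.

The group $\widehat\cG_j$ commutes with the nonamenable algebra $\cG_j''$. By Theorem \ref{theo:amenable}, there is a small set $E$ with $\inf\{\|e_Eu\|_2:u\in\widehat\cG_j\}>0$. Lemma \ref{lem:average} and \eqref{eq:confined} show that $Q_j$ is confined at some index $i(j)$.

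Suppose that $i(j)=i(l)=i$ with $j\neq l$, and let $H=H(i,I)$. Since $P_j\subset Q_l$, we have $Z_H(P_j)\geq Z_H(Q_l)=1$. Also $Z_H(Q_j)=1$. Lemma \ref{lem:index}, applied to $P_j$, $Q_j$ and $\widehat\cG_j$, shows that $H$ has finite index. This is a contradiction. Hence $j\mapsto i(j)$ is injective.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:count}]
(1) Absorbing the amplification into one tensor factor, we may assume that $M=P_1\ot\cdots\ot P_m$. Apply Theorem \ref{theo:count} with $A=\C$ and $\cG_j=\U(P_j)$.

(2) Suppose that $G$ is measure equivalent to $\Lambda=\Lambda_1\times\dots\times\Lambda_m$, with all $\Lambda_j$ nonamenable. Then there are free ergodic probability measure preserving actions $G\act X$ and $\Lambda\act Y$ that are stably orbit equivalent \cite{Fur99}. Let $\Z\act X_0$ be a free ergodic probability measure preserving action. Its orbit relation is hyperfinite, hence isomorphic to all its amplifications. So the product actions $G\times\Z\act X\times X_0$ and $\Lambda\times\Z\act Y\times X_0$ are orbit equivalent.

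Put $A=L^\infty(X\times X_0)$ and $B=A\rtimes\Z$. Then $B$ is amenable, and the factor $M=B\rtimes G$ can also be written $A\rtimes(\Lambda\times\Z)$. Apply Theorem \ref{theo:count} to the groups of canonical unitaries of $\Lambda_1\times\Z,\Lambda_2,\dots,\Lambda_m$.

(3) The group $F$ is nonamenable \cite{OAI26}, and $L(F^n)=L(F)^{\ot n}$ is a factor. So this follows from (1) with $B=\C$ and from (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
By Theorem \ref{thm:count}(1) with $n=1$ and $B=\C$, one of the two factors, say $Q$, is amenable. Then $Q\cong R$ by Connes' theorem, and $P\cong L(F)$ by \cite[Theorem 1.1]{JW26a}. The last assertion is contained in Theorem \ref{thm:count}(3).
\end{proof}

\subsection{The groups $T$ and $V$}
Interior intervals do not see the two endpoints of $\fC$, and this leaves room for the hyperfinite tensor factor of $L(F)$. For $T$ and $V$ there is no such room.

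\begin{proof}[Proof of Theorem \ref{thm:prime}]
Put $B=L^\infty(X)$ and $M=B\rtimes G$. This is a nonamenable factor, because the action is ergodic and $G$ is nonamenable with infinite nontrivial conjugacy classes. Suppose that $M=P\ot Q$ with $P,Q$ of type II$_1$. We may assume that $P$ is nonamenable.

By Theorem \ref{thm:solid} and \eqref{eq:confined}, applied with $n=1$, we have $Z_{G_{[01]}}(Q)=1$. Both $[0]$ and $[1]$ are images of $[01]$ under elements of $T$. By Lemma \ref{lem:z}(2), it follows that $Z_H(Q)=1$ for $H=G_{[0]}$ and for $H=G_{[1]}$.

Fix one of these two groups $H$. Choose a finite trace projection $e\in Q'\cap\langle M,e_H\rangle$ with $\|(1-e)1\|_2\leq1/8$. Then $\|(1-e)u\|_2\leq1/8$ for all $u\in\U(Q)$. Choose a finite set $S\subset G$ with $\Tr(e(1-e_{SH})e)\leq1/64$. By \eqref{eq:trace}, we have $\|(1-e_{SH})eu\|_2\leq1/8$. Hence
\[\|(1-e_{SH})u\|_2\leq1/4\qquad\text{for all } u\in\U(Q).\]

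Let $S_0$ and $S_1$ be the finite sets obtained for $G_{[0]}$ and $G_{[1]}$. The set $E=S_0G_{[0]}\cap S_1G_{[1]}$ is finite, since $G_{[0]}\cap G_{[1]}$ is trivial. Moreover $\|e_Eu\|_2\geq1/2$ for all $u\in\U(Q)$. Lemma \ref{lem:average}, applied with trivial subgroups $H_i$, gives $Q\prec B$. As $B$ is abelian, its basic construction is of type I. Thus the II$_1$ factor $Q$ embeds unitally in a finite von Neumann algebra of type I, which is impossible.
\end{proof}

\begin{thebibliography}{dSDK23}

\bibitem[AD87]{AD87} C.~Anantharaman-Delaroche. Syst\`emes dynamiques non commutatifs et moyennabilit\'e. \emph{Math. Ann.}, 279:297--315, 1987.

\bibitem[CFP96]{CFP96} J.~W. Cannon, W.~J. Floyd and W.~R. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math.}, 42:215--256, 1996.

\bibitem[Con76]{Con76} A.~Connes. Classification of injective factors. \emph{Ann. of Math.}, 104:73--115, 1976.

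\bibitem[dSDK23]{dSDK23} R.~de Santiago, P.~DeBonis and K.~Khan. McDuff and prime von Neumann algebras arising from Thompson-like groups. arXiv:2312.08345, 2023.

\bibitem[DHI19]{DHI19} D.~Drimbe, D.~Hoff and A.~Ioana. Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups. \emph{J. Reine Angew. Math.}, 757:197--246, 2019.

\bibitem[Far03]{Far03} D.~Farley. Proper isometric actions of Thompson's groups on Hilbert space. \emph{Int. Math. Res. Not.}, (45):2409--2414, 2003.

\bibitem[Fuj26]{Fuj26} K.~Fujiwara. Thompson's group $F$ is not weakly amenable. arXiv:2610.27932, 2026.

\bibitem[Fur99]{Fur99} A.~Furman. Orbit equivalence rigidity. \emph{Ann. of Math.}, 150:1083--1108, 1999.

\bibitem[Ge98]{Ge98} L.~Ge. Applications of free entropy to finite von Neumann algebras, II. \emph{Ann. of Math.}, 147:143--157, 1998.

\bibitem[HO17]{HO17} U.~Haagerup and K.~K. Olesen. Non-inner amenability of the Thompson groups $T$ and $V$. \emph{J. Funct. Anal.}, 272:4838--4852, 2017.

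\bibitem[Hug09]{Hug09} B.~Hughes. Local similarities and the Haagerup property. \emph{Groups Geom. Dyn.}, 3:299--315, 2009.

\bibitem[JW26a]{JW26a} B.~Jiang and W.~Wu. Central sequences and McDuff decompositions of the Thompson group factor. arXiv:2612.03653, 2026.

\bibitem[JW26b]{JW26b} B.~Jiang and W.~Wu. Thompson's group factor and the von Neumann--Day problem. arXiv:2612.20580, 2026.

\bibitem[Jol98]{Jol98} P.~Jolissaint. Central sequences in the factor associated with Thompson's group $F$. \emph{Ann. Inst. Fourier}, 48:1093--1106, 1998.

\bibitem[KV83]{KV83} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem[KL26]{KL26} S.-h. Kim and Y.~Lodha. A note on the proof of nonamenability of $F$. arXiv:2610.18360, 2026.

\bibitem[OAI26]{OAI26} OpenAI. Thompson's group $F$ is nonamenable. Preprint, September 2026.

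\bibitem[Oza04]{Oza04} N.~Ozawa. Solid von Neumann algebras. \emph{Acta Math.}, 192:111--117, 2004.

\bibitem[OP04]{OP04} N.~Ozawa and S.~Popa. Some prime factorization results for type II$_1$ factors. \emph{Invent. Math.}, 156:223--234, 2004.

\bibitem[Pet09]{Pet09} J.~Peterson. $L^2$-rigidity in von Neumann algebras. \emph{Invent. Math.}, 175:417--433, 2009.

\bibitem[Pop06]{Pop06} S.~Popa. Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.}, 165:369--408, 2006.

\bibitem[Pop08]{Pop08} S.~Popa. On the superrigidity of malleable actions with spectral gap. \emph{J. Amer. Math. Soc.}, 21:981--1000, 2008.

\bibitem[PV14]{PV14} S.~Popa and S.~Vaes. Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups. \emph{Acta Math.}, 212:141--198, 2014.

\bibitem[Sin11]{Sin11} T.~Sinclair. Strong solidity of group factors from lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$. \emph{J. Funct. Anal.}, 260:3209--3221, 2011.

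\bibitem[Tak03]{Tak03} M.~Takesaki. \emph{Theory of operator algebras III}. Springer, 2003.

\bibitem[Zim77]{Zim77} R.~J. Zimmer. Hyperfinite factors and amenable ergodic actions. \emph{Invent. Math.}, 41:23--31, 1977.

\end{thebibliography}

\end{document}
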